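\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exe}[thm]{Example}
\newcommand{\br}{\mathbf R}
\newcommand{\bg}{\mathbf G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mn}[1]{\Vert#1\Vert}
\newcommand{\ol}{\overline}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Semiglobal solvability]{On the semiglobal solvability of analytic systems of pseudodifferential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

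The subject of this paper is the solvability of square systems of pseudodifferential operators on compact sets of arbitrary size. Throughout, $M$ is a real analytic manifold and $P\in\Psi^m_{cl}(M)$ is a properly supported classical $N\times N$ system acting on half densities, with symbol $p+p_{m-1}+\cdots$. The principal symbol $p$ will be real analytic and diagonalizable, see Definition~\ref{diagdef}. Its eigenvalues are complex and may cross.

One calls $P$ solvable at a compact set $K\subset M$ if $Pu=f$ has a distribution solution near $K$ for every $f$ in a subspace of $C^\infty$ of finite codimension. The loss of derivatives is $\mu$ if data in the Sobolev space $H^{loc}_{(s)}$ give solutions in $H^{loc}_{(s+m-\mu)}$. The problem is local when $K$ is a point, and semiglobal in general. Already for $P=D_1$ one derivative is lost.

For scalar operators of principal type, the relevant property is condition $(\Psi)$ of Nirenberg and Treves \cite{NT}: for every smooth $a\ne0$,
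\begin{multline}\label{psi}
\text{$\im(ap)$ has no change of sign from $-$ to $+$}\\
\text{along the oriented bicharacteristics of $\re(ap)$.}
\end{multline}
We say that $p$ satisfies $(\ol\Psi)$ if $\ol p$ satisfies $(\Psi)$, and that it satisfies $(P)$ if both conditions hold. Moyer and H\"ormander proved that $(\Psi)$ holds near $K$ if $P$ is solvable at $K$, see \cite[Corollary~26.4.8]{H}. For the local problem the condition is also sufficient. Under $(P)$ the loss is one, by \cite{NT} for analytic symbols and by Beals and Fefferman \cite{BF} for smooth ones. Under $(\Psi)$ the sufficiency is due to Dencker \cite{D1}, and Lerner \cite{L3} reduced the loss to $3/2$. Lerner also showed that solvability with a loss of one derivative can fail for smooth symbols \cite{L1}, and asked which further hypotheses restore it \cite{L2}. For analytic operators acting on microfunctions, sufficiency had been proved by Tr\'epreau \cite{Tr}.

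In the semiglobal problem one also has to exclude trapped bicharacteristics. Duistermaat and H\"ormander \cite{DH} solved it for real $p$, with a loss of one derivative. H\"ormander \cite{H78} solved it under condition $(P)$, with a loss of $1+\ep$. We know of no published semiglobal theorem under condition $(\Psi)$. The local proofs gain a small constant from the size of the support and use it to absorb errors, and on a large set there is no such constant.

For systems of principal type with constant characteristics, Dencker \cite{D2} proved that condition $(\Psi)$ on the eigenvalues is equivalent to local solvability, with a loss of $3/2$ derivatives. He raised the question whether the condition is sufficient when the principal symbol is only diagonalizable.

We shall show that in the analytic category it is sufficient semiglobally, and with the optimal loss. A diagonalizable analytic system whose eigenvalues satisfy $(\Psi)$ is solvable with a loss of exactly one derivative at every non-trapping compact set, and smooth data give smooth solutions, see Theorem~\ref{main}. For scalar operators only the principal symbol has to be analytic. The proof rests on a Holmgren theorem in phase space for sequences of approximate solutions, Theorem~\ref{defect}. We prove nothing about principal symbols that are only smooth.

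\section{Statement of results}

We write $\{a,b\}=H_ab=\partial_\xi a\cdot\partial_xb-\partial_xa\cdot\partial_\xi b$. Analytic always means real analytic.

\begin{defn}\label{diagdef}
The system $P$ is \emph{analytically diagonalizable of principal type} if every $\rho_0\in T^*M\setminus0$ has a conic neighborhood in which
\begin{equation}\label{diag}
a\,p\,b=\diag(\lambda_1,\dots,\lambda_N),\qquad d\lambda_j\ne0\ \text{ when }\lambda_j=0,
\end{equation}
where $a$ and $b$ are invertible analytic matrices, homogeneous of degree $0$. It satisfies condition $(\Psi)$ over an open subset of $M$ if all the $\lambda_j$ do.
\end{defn}

We call the $\lambda_j$ eigenvalues, as they are when $a=b^{-1}$. Those that vanish at $\rho_0$ are the irreducible factors of the germ of $\det p$, so they are unique up to order and non-vanishing factors. The definition covers the systems of \cite{D2} when $p$ is analytic. In fact, the eigenvalue near $0$ and its spectral projection are then analytic, and there are no Jordan blocks by \cite[Proposition~2.10]{D2}.

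\begin{defn}\label{invdef}
A non-empty closed conic set $S\subset T^*M\setminus0$ is \emph{invariant} if the following holds. Whenever $\varphi\in C^\infty$ is real and $\varphi|_S$ has a local maximum at $\rho$, there is an eigenvalue with
\[
\lambda_j(\rho)=H_{\lambda_j}\varphi(\rho)=0 .
\]
We say that $P$ is \emph{non-trapping} at $K$ if no invariant set lies over $K$.
\end{defn}

For scalar operators, Bony's theorem \cite{B}, \cite[Section~8.5]{H} shows that $S$ is invariant precisely when it is contained in $p^{-1}(0)$ and is preserved by the flows of $H_{\re p}$ and $H_{\im p}$. The same is true, with the eigenvalue in place of $p$, for constant characteristics. A semibicharacteristic which starts in such a set stays in it. Hence our condition follows from the non-trapping condition of \cite{H78}, and for real $p$ it is that of \cite{DH}.

\begin{thm}\label{main}
Let $P\in\Psi^m_{cl}(M)$ be an $N\times N$ system which is analytically diagonalizable of principal type. If $N>1$, assume that $p_{m-1}$ is also analytic. Let $P$ be non-trapping at the compact set $K$ and satisfy condition $(\Psi)$ over a neighborhood of $K$. Then:
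\begin{enumerate}
\item[(i)] If $u\in\mathcal E'(K)$ and $P^*u\in H_{(s)}$, then $u\in H_{(s+m-1)}$.
\item[(ii)] The space $\mathcal N(K)=\{v\in\mathcal E'(K):P^*v=0\}$ is a finite dimensional subspace of $C_0^\infty(K)$. If $-\infty<s\le\infty$ and $f\in H^{loc}_{(s)}$ is orthogonal to $\mathcal N(K)$, then there is $u\in H^{loc}_{(s+m-1)}$ with $Pu=f$ near $K$.
\end{enumerate}
\end{thm}

Thus a scalar operator with analytic principal symbol which is non-trapping at $K$ is solvable there if and only if $(\Psi)$ holds near $K$, and then the loss is one. The theorem is false for smooth symbols by \cite{L1}. It is also false without diagonalizability, by \cite[Example~2.15]{D2}, where the symbols can be chosen analytic. We do not claim that non-trapping is necessary.

Let $u_n$ be a bounded sequence in $H_{(s)}$ with supports in a fixed compact set. Its \emph{defect set} is the complement of the set of points at which some $A\in\Psi^s$ with $\mn{Au_n}\to0$ is elliptic, compare G\'erard \cite{G}. Here $\mn\cdot$ is the $L^2$ norm.

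\begin{thm}\label{defect}
Let $P$ and $K$ be as in Theorem~\ref{main}, but without the non-trapping assumption. If $u_n\in C_0^\infty(K)$ and
\[
\mn{u_n}_{(s)}=1,\qquad \mn{u_n}_{(s-1)}+\mn{P^*u_n}_{(s+1-m)}\to0,
\]
then the defect set of $u_n$ is invariant.
\end{thm}

This is an $L^2$ counterpart of the theorem of Hanges and Sj\"ostrand \cite{HS} on the propagation of analytic singularities along Nagano leaves.

In Section~\ref{micro} we state a maximal estimate for a single eigenvalue, and in Section~\ref{proof} we derive Theorem~\ref{main} from Theorem~\ref{defect}. The maximal estimate is proved in Sections~\ref{aver}--\ref{maxi} by comparison with representations of a nilpotent group. That strategy is due to Helffer and Nourrigat \cite{HN} and Nourrigat \cite{N2}; for its recent development see \cite{AMY,Mo}. The multiplier in Section~\ref{mult} uses a metric of the type introduced in \cite{BF} and a monotone factor of the symbol, as in \cite[Chapter~27]{H} and \cite{D1}. Section~\ref{propag} contains the proof of Theorem~\ref{defect}, which is the step from local to semiglobal. There we lift the equation to the parameter space of the Hamilton flows, where it becomes a differential system with analytic coefficients. The decoupling of crossing eigenvalues uses iterated $T^*T$ products, an idea from the theory of Radon transforms \cite{CNSW}.

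\begin{exe}
Suppose that there is a real $\varphi$, homogeneous of degree $0$, with $H_{\lambda_j}\varphi\ne0$ at the zeros of each $\lambda_j$ over $K$. Then $P$ is non-trapping at $K$, since $\varphi$ has a maximum on every closed conic set over $K$. If $K=\{x_0\}$, it suffices that $\partial_\xi\lambda_j\ne0$ at the zeros, as one sees by taking $\varphi$ linear in $x$.
\end{exe}

\begin{exe}
On $\br^4$ let $\lambda=\xi_1-ix_1^2(\xi_2+x_1x_3^2|\xi|)$. This symbol satisfies $(\Psi)$ but not $(P)$. It has two dimensional bicharacteristics in the set $x_3=\xi_1=\xi_2=0$, so the adjoint is not subelliptic. Taking $\varphi=x_1$, we find that every operator with principal symbol $\lambda$ is solvable at every compact set with a loss of one derivative. So is every system with principal symbol $\diag(\lambda,\xi_1)$ and analytic term of order $0$, although the eigenvalues cross.
\end{exe}

\section{The microlocal estimates}\label{micro}

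Let $\op(a)=a^w(x,hD)$, $0<h\le1$, be the semiclassical Weyl quantization on $L^2(\br^d)$. For operators, $O(\cdot)$ refers to the operator norm. We shall use the standard rules \cite{Z}
\begin{equation}\label{calc}
\begin{gathered}
\op(a)\op(b)=\op(ab)+\tfrac h{2i}\op(\{a,b\})+O(h^2),\\
\tfrac ih[\op(a),\op(b)]=\op(\{a,b\})+O(h^2).
\end{gathered}
\end{equation}
If $g$ is real and in a bounded subset of $C_0^\infty$, and $U=\exp(ih^{-1}\op(g))$, then
\begin{equation}\label{egorov}
U\op(b)U^{-1}=\op(b\circ\exp H_g)+O(h^2).
\end{equation}
The last error is at most $h^2$ times a seminorm of $g$ and a seminorm of $b$.

\begin{lem}\label{noether}
Given finitely many real functions $g_j$, analytic near $\rho_0$, there are $k$ and a neighborhood $\omega$ of $\rho_0$ such that every iterated Poisson bracket of the $g_j$ is a linear combination of those of length $\le k$, with coefficients analytic in $\omega$. If $\chi\in C_0^\infty(\omega)$ is real, the same holds in $\br^{2d}$ for the functions $\chi g_j$, with coefficients in $C_0^\infty$.
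\end{lem}

\begin{proof}
The ring of analytic germs is Noetherian, which gives the claim for brackets of length $k+1$. Leibniz' rule then gives it for all longer ones. If $g_I$ is a bracket of length $l$, then
\[
\{\chi g_j,\chi^lg_I\}=\chi^{l+1}\{g_j,g_I\}+l\chi^lg_I\{g_j,\chi\}+\chi^lg_j\{\chi,g_I\}.
\]
By induction, the brackets of the $\chi g_j$ of length $\le l$ generate the same ideal as the functions $\chi^{|I|}g_I$, $|I|\le l$. These ideals are constant for $l\ge k$.
\end{proof}

\begin{prop}\label{maxprop}
Let $q$ be analytic and satisfy $(\ol\Psi)$ near $\rho_0$, with $q(\rho_0)=0$ and $dq(\rho_0)\ne0$. If $\vartheta\in C_0^\infty$ is supported sufficiently near $\rho_0$, then
\begin{equation}\label{maxest}
\mn{\op(\vartheta\ol q)u}\le C\big(\mn{\op(\vartheta q)u}+h\mn u\big),\qquad u\in L^2,\quad 0<h\le1 .
\end{equation}
\end{prop}

The proof is postponed to Section~\ref{maxi}; here we reduce it to a normal form. By \eqref{calc}, the statement is not affected if $q$ is multiplied by a non-vanishing function. It is also invariant under local canonical transformations, since these can be quantized by unitary operators with errors $O(h)$, see \cite[Chapter~11]{Z}.

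Choose linear symplectic coordinates $(t,\tau,y)$, $y\in\br^{2d-2}$, with $\rho_0=0$ and $\partial_\tau q(0)\ne0$. By the Weierstrass preparation theorem, $q$ is a non-vanishing factor times $\tau-a(t,y)+if(t,y)$, with $a$ and $f$ real. Complete $t$ and $\tau-a$ to analytic symplectic coordinates. Since $\{f,t\}=0$, we may then assume that
\begin{equation}\label{normal}
q=\tau+if(t,y),
\end{equation}
with $f$ real and analytic. Condition $(\ol\Psi)$ says that for every $y$ near $0$, the function $\phi=f(\cdot,y)$ satisfies
\begin{equation}\label{sign}
\phi(t)>0\ \text{ and }\ t'>t\implies\phi(t')\ge0 .
\end{equation}
Note that \eqref{sign} is preserved under pointwise limits.

\section{Proof of Theorem~\ref{main}}\label{proof}

In this section we assume Theorem~\ref{defect}. We first show that $P$ is non-trapping at some compact neighborhood $K'$ of $K$. Otherwise there are invariant sets $S_n$ over neighborhoods shrinking to $K$, and a subsequence converges in the Hausdorff metric of the cosphere bundle to a set $S$ over $K$. If $\varphi|_S$ has a local maximum at $\rho$, then $\varphi-|\cdot-\rho|^2$ has local maxima on $S_n$ at points tending to $\rho$. Passing to the limit, we find that $S$ is invariant, a contradiction.

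We may assume that $(\Psi)$ holds over a neighborhood of $K'$. Then for every $s$,
\begin{equation}\label{apriori}
\mn u_{(s)}\le C_s\big(\mn{P^*u}_{(s+1-m)}+\mn u_{(s-1)}\big),\qquad u\in C_0^\infty(K').
\end{equation}
In fact, if this failed we would get a sequence as in Theorem~\ref{defect}, and its defect set would be an invariant set over $K'$. By Friedrichs' lemma, \eqref{apriori} extends to all $u\in H_{(s)}$ with support in the interior of $K'$ for which the right side is finite.

To prove (i) we may assume $m=1$, by composing $P^*$ with an elliptic scalar operator. We claim that for each $s_0$ there is $\delta\in(0,1/2)$ such that
\begin{equation}\label{step}
u\in\mathcal E'(K)\cap H_{(s_0-\delta)},\quad P^*u\in H_{(s)},\quad |s-s_0|\le\delta\implies u\in H_{(s)}.
\end{equation}
Let $A_\ep$ be scalar operators with the symbols $a_\ep=\langle\xi\rangle^{s-s_0}(1+\ep\langle\xi\rangle)^{-2\delta}$ and with kernels supported close to the diagonal. Then $A_\ep u\in H_{(s_0)}$ is supported in the interior of $K'$. We have $[P^*,A_\ep]=R_\ep A_\ep+R_\ep'$, where $R'_\ep$ is bounded in $\Psi^{s-s_0-1}$ and $R_\ep$ has the symbol $-i\{p^*,\log a_\ep\}$. This symbol is $O(\delta)$ in $S^0$, uniformly in $\ep$. So \eqref{apriori} gives
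\[
\mn{A_\ep u}_{(s_0)}\le C'_{s_0}\delta\mn{A_\ep u}_{(s_0)}+C\big(\mn{P^*u}_{(s)}+\mn u_{(s-1)}\big).
\]
Taking $\delta$ small and letting $\ep\to0$, we obtain \eqref{step}. Now (i) follows by applying \eqref{step} with $s_0=\sup\{s'\le s:u\in H_{(s')}\}$.

The same argument gives (i) for small compact neighborhoods of $K$. Statement (ii) follows from this by the closed graph and Hahn--Banach theorems, exactly as in the proof of \cite[Theorem~26.1.7]{H}, which uses no other property of $P$. \qed

\section{The averaging operators}\label{aver}

Let $g_1,g_2\in C_0^\infty(\br^{2d})$ be real. Assume, as in Lemma~\ref{noether}, that all their brackets are combinations with $C_0^\infty$ coefficients of those of length $\le k$. Put $r=k+1$.

Let $\fg$ be the free nilpotent Lie algebra of step $r$ with generators $e_1,e_2$. Complete these to a basis $e_i$ consisting of brackets, and let $|i|$ be the length of $e_i$. Let $g_i$ be the corresponding Poisson bracket of $g_1,g_2$, and put $g_a=\sum a_ig_i$ for $a=\sum a_ie_i$. We identify $\fg$ with its group $\bg$ through exponential coordinates, and write $\delta_\ell e_i=\ell^{|i|}e_i$. For $0<\ell\le1$ and $\phi\in L^1(\bg)$, define the bounded operators
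\[
X_\ell(a)=ih^{-1}\op(g_{\delta_\ell a}),\qquad U_\ell(a)=e^{X_\ell(a)},\qquad U_\ell(\phi)=\int\phi(a)U_\ell(a)\,da .
\]
We extend $X_\ell$ complex linearly. The $U_\ell(a)$ are unitary, and $U_\ell(\phi)^*=U_\ell(\phi^*)$ where $\phi^*(a)=\ol{\phi(-a)}$. If $\phi_t$ is the push-forward of $\phi\,da$ by $\delta_t$, then $U_\ell(\phi_t)=U_{t\ell}(\phi)$.

Elements of the enveloping algebra are regarded as distributions supported at $0$. Thus $e_i^*=-e_i$ and $b*\phi=-Y_b\phi$, where $Y_b$ is the right invariant vector field defined by $b\in\fg$.

\begin{lem}\label{averlem}
For $\phi,\psi\in C_0^\infty(\bg)$, $b\in\fg$ and small $\ell$ we have, uniformly in $h$,
\begin{gather*}
X_\ell(b)U_\ell(\phi)=U_\ell(b*\phi)+O(\ell^2),\qquad U_\ell(\phi)X_\ell(b)=U_\ell(\phi*b)+O(\ell^2),\\
U_\ell(\psi)U_\ell(\phi)=U_\ell(\psi*\phi)+O(\ell^2).
\end{gather*}
If $\vartheta\in C_0^\infty$, the commutators of $\op(\vartheta)$ with $X_\ell(b)$ and $U_\ell(\phi)$ are $O(\ell)$.
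\end{lem}

\begin{proof}
The last statement follows from \eqref{calc}. Keep $a$ in a compact set and put $\Phi_a=\exp H_{g_a}$. By \eqref{egorov},
\[
U_\ell(a)X_\ell(b)U_\ell(a)^{-1}=ih^{-1}\op(g_{\delta_\ell b}\circ\Phi_{\delta_\ell a})+O(\ell^2).
\]
Expand the symbol along the flow by Taylor's formula, with integral remainder of order $r$. The brackets of length $\le r$ add up to $g_{\delta_\ell b'}$, where $b'=e^{\ad a}b\in\fg$. All other terms have a factor $\ell^{r+1}$ and involve brackets, possibly composed with the flow.

The vector $\mathbf g=(g_i)_{|i|\le k}$ satisfies a linear differential equation along the flow, so $\mathbf g\circ\Phi_a=\mathsf M(a,\cdot)\mathbf g$ with a smooth matrix $\mathsf M$. Hence the other terms have the form $\ell^{k+2}\sum_{|i|\le k}c_ig_i$, where the $c_i$ and their $a$ derivatives are bounded in $C_0^\infty$. Since $ih^{-1}\op(c_ig_i)=\op(c_i)X_1(e_i)+O(1)$, we get
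\[
U_\ell(a)X_\ell(b)U_\ell(a)^{-1}=X_\ell(e^{\ad a}b)+\ell^2\sum_jB_j(a)X_\ell(e_j)+O(\ell^2),
\]
where $B_j$ and $\partial_aB_j$ are $O(1)$.

By Duhamel's formula, the derivative of $U_\ell$ at $a$ in the direction $b''$ is
\[
\int_0^1U_\ell(ta)X_\ell(b'')U_\ell(ta)^{-1}\,dt\;U_\ell(a).
\]
The value $b''$ of $Y_b$ at $a$ is determined by $\int_0^1e^{t\ad a}b''\,dt=b$. Thus
\[
Y_{e_i}U_\ell=X_\ell(e_i)U_\ell+\ell^2\sum_jB_{ij}X_\ell(e_j)U_\ell+O(\ell^2),
\]
with the same bounds on $B_{ij}$. For small $\ell$ we can invert the matrix $I+\ell^2(B_{ij})$, which gives
\[
X_\ell(e_i)U_\ell=Y_{e_i}U_\ell+\ell^2\sum_jB'_{ij}Y_{e_j}U_\ell+O(\ell^2).
\]
Multiplying by $\phi$ and integrating by parts, we obtain the first formula. The second follows by taking adjoints.

Let $\phi^b$ be the left translate of $\phi$ by $b$. By the first formula, the $t$ derivative of $U_\ell(-tb)U_\ell(\phi^{tb})$ is $O(\ell^2)$, locally uniformly in $b$. So $U_\ell(b)U_\ell(\phi)=U_\ell(\phi^b)+O(\ell^2)$. Integration against $\psi(b)$ gives the third formula.
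\end{proof}

Put $Z=e_1+ie_2$, $\ol Z=e_1-ie_2$ and $\Delta=Z^*Z+\ol Z^*\ol Z=-2(e_1^2+e_2^2)$. If $\beta$ is an even Schwartz function on $\br$ whose Fourier transform has compact support, then $\beta(\sqrt\Delta)$ acts on $L^2(\bg)$ by convolution with a function in $C_0^\infty(\bg)$. This follows from Hulanicki's theorem \cite{Hu} and the finite propagation speed \cite{Me}.

Choose such a $\beta$ which is non-increasing on $[0,\infty)$ with $\beta(0)=1$. For example, normalize $\int_x^\infty t\beta_0(t)^2dt$, where $\beta_0\ne0$ is real and of the same class. Let $\sigma$ and $\gamma$ be the kernels corresponding to $\beta(x)$ and $(\beta(x/2)-\beta(x))/x^2$. Then $\int\sigma=1$ and $\sigma_{1/2}-\sigma=\gamma*\Delta$.

The kernel $E_L=\sum_{0\le j<L}4^{-j}\gamma_{2^{-j}}$ corresponds to $(\beta(2^{-L}x)-\beta(x))/x^2$, which lies between $0$ and $x^{-2}$. Since $\bg$ is amenable, it follows that
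\begin{equation}\label{pos}
0\le E_L,\qquad E_L*\Delta*E_L\le E_L\qquad\text{in every unitary representation.}
\end{equation}
For fixed $h$ we have $U_\ell(\sigma)\to I$ in norm as $\ell\to0$, so
\begin{equation}\label{repro}
I=U_{2^{-j_0}}(\sigma)+\sum_{j\ge j_0}U_{2^{-j}}(\gamma*\Delta).
\end{equation}
By Lemma~\ref{averlem}, $U_\ell(\gamma*\Delta)=-2\ell\sum_{i=1}^2U_\ell(\gamma*e_i)X_1(e_i)+O(\ell^2)$. Hence, for small dyadic $\ell$,
\begin{equation}\label{approx}
\mn{u-U_1(\sigma_\ell)u}\le C\ell\big(\mn{X_1(e_1)u}+\mn{X_1(e_2)u}+\mn u\big).
\end{equation}

\section{The multiplier estimate}\label{mult}

In this section and the next, $q$ has the form \eqref{normal}. Choose $c_0>0$ so that \eqref{sign} and the relations of Lemma~\ref{noether} for $\tau$ and $f$ hold in a neighborhood of the set $|t|,|\tau|,|y|\le4c_0$. Outside this set, modify $f$ so that $f\in C_0^\infty$.

Let $\omega$ be the set where $|t|,|\tau|,|y|<c_0$. We use Section~\ref{aver} with $g_1+ig_2=\chi q$, where $\chi$ is a real cutoff as in Lemma~\ref{noether} which equals $1$ on $\omega$. Fix $\vartheta\in C_0^\infty(\omega)$ with $0\le\vartheta\le1$, and put $\Theta=\op(\vartheta)$.

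\begin{prop}\label{multprop}
There is $C_0$ with the following property. For every $\ep>0$ there is $C_\ep$ such that, for small enough $\ell$, all $h$ and all $u=\Theta v$,
\begin{equation}\label{multest}
\begin{split}
\mn{X_\ell(e_2)u}^2\le{}&C_0\mn u^2+\ep\sum_i\mn{X_\ell(e_i)u}^2\\
&+C_\ep\big(\mn{X_\ell(Z)u}^2+h\mn v^2\big).
\end{split}
\end{equation}
\end{prop}

The essential point is that $C_0$ does not depend on $\ep$. For $\ell\le h$ the estimate is trivial, so we assume $h\le\ell$.

For $i\ge2$ let $f_i(t,y)$ be the bracket of $\tau$ and $f$ corresponding to $e_i$. We choose the basis so that the $\partial_t^jf$, $j<r$, are among the $f_i$. Each $f_i$ is a sum of iterated brackets in $y$ of the $\partial_t^jf$ with $j<|i|$. Since $|\partial_y\{a,b\}|\le C(|\partial_ya|+|\partial_yb|)$ for fixed $a,b\in C_0^\infty$, we have
\begin{equation}\label{grad}
|\partial_yf_i|\le C\sum_{j<|i|}|\partial_y\partial_t^jf| .
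\end{equation}

Fix $|t_0|\le2c_0$. For $s\in I=[-1,1]$ put
\[
F_i(s,w)=\ell^{|i|}h^{-1}f_i(t_0+\ell s,h^{1/2}w),\qquad F=F_2 .
\]
With $\kappa=\ell^{1/2}$, define the weights
\begin{gather*}
A(w)=1+\max_i\sup_{s\in I}|F_i(s,w)|,\qquad D(w)=\max_{j<r}\sup_{s\in I}|\partial_w\partial_s^jF(s,w)|,\\
R^2=A/\kappa+D^2/\kappa^2 .
\end{gather*}
We have $|\partial_w^\beta F_i|\le C_\beta\ell h^{|\beta|/2-1}$, and $|\partial_wF_i|\le CD$ by \eqref{grad}. Hence $|\nabla A|\le CD$ and $|\nabla D|\le C\ell$. It follows that $R\ge1$ is uniformly Lipschitz continuous, and that
\begin{equation}\label{rest}
hR^2\le C\kappa,\qquad \ell R^2\le\kappa(A+DR).
\end{equation}
So $R^{-2}|dw|^2$ is uniformly a slowly varying and temperate metric. Let $S(R^j)$ denote its symbol classes. The functions $F_i/\kappa$ are bounded in $S(R^2)$.

When $h^{1/2}|w|\le4c_0$ and $\ell$ is small, Lemma~\ref{noether} gives $|\partial_sF_i|\le C\ell\sum_j|F_j|$ for $|i|=r$. Using also Gr\"onwall's inequality, we find there that
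\begin{equation}\label{poly}
|\partial_s^rF|\le C\ell A,\qquad A^2\le C\Big(1+\sum_iF_i(s,w)^2\Big),\qquad s\in I .
\end{equation}

Let $\mathcal P$ be the space of real polynomials of degree $<r$. For $\alpha\in\mathcal P$ with $0\le\alpha\le1=\max\alpha$ on $I$, let $\mathcal C_\alpha$ be the set of $\phi\in\mathcal P$ such that $\phi/\alpha$ is non-decreasing on the subset of $I$ where $\alpha>0$.

\begin{lem}\label{polylem}
There is a linear map $L_\alpha\colon\mathcal P\to C_0^\infty(-1,1)$ such that
\[
(L_\alpha\phi)'+2\phi L_\alpha\phi\ge1_{|s|\le1/2}\,\phi^2-C_1,\qquad\phi\in\mathcal C_\alpha,
\]
where $C_1$ depends only on $r$.
\end{lem}

\begin{proof}
There is $0\le\psi\in C_0^\infty(-1,1)$ with $\psi=1$ for $|s|\le1/2$ and $|\psi'|\le C\alpha$, where $C$ depends only on $r$. In fact, on each side we can take $\psi'$ to be a multiple of $\alpha$ times a fixed bump function, since all norms on $\mathcal P$ are equivalent.

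If $\phi\in\mathcal C_\alpha$, the monotone rational function $B=\phi/\alpha$ has no pole in $(-1,1)$. Put $L_\alpha\phi=\psi^2\phi/\alpha$ on the span of $\mathcal C_\alpha$, and extend linearly. Since $B'\ge0$ and $\alpha\le1$,
\[
(\psi^2B)'+2\psi^2\alpha B^2\ge-2C\psi|\phi|+2\psi^2\phi^2\ge\psi^2\phi^2-C^2 .\qedhere
\]
\end{proof}

\begin{lem}\label{pointlem}
For every $\ep>0$ there is $C_\ep$ such that the following holds when $\ell$ is small enough. If $h^{1/2}|w_0|\le2c_0$, there are real $c_j\in C_0^\infty(-1,1)$ with $\mn{c_j}_{C^1}\le C_\ep$ such that $b=\sum_{j<r}c_j(s)\partial_s^jF(0,w)$ satisfies
\[
\partial_sb+2bF\ge1_{|s|\le1/2}\,F^2-C_1-\ep A^2\qquad\text{for }s\in I,\ |w-w_0|\le R(w_0).
\]
\end{lem}

\begin{proof}
Suppose not. Then there are sequences $h_n\le\ell_n\to0$, $t_n$ and $w_n$ such that no $c_j$ of norm $\le n$ work in the ball $B_n=\{|w-w_n|\le R(w_n)\}$. We suppress $n$ in $F$, and write $A,D,R$ for the values at $w_n$.

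By \eqref{rest}, the points $w_n+Rz$ with bounded $z$ eventually lie in the region where \eqref{sign} and \eqref{poly} hold. So for $w_n'\in B_n$, the sequence $F(\cdot,w'_n)/A(w'_n)$ is relatively compact in $C^{r-1}(I)$, and its limit points belong to $\mathcal P$. We claim that, after passing to a subsequence, there is one $\alpha$ such that all these limit points lie in $\mathcal C_\alpha$, for every choice of $w_n'$.

The claim proves the lemma. In fact, it means that $F(\cdot,w)$ has distance $o(A(w))$ from $\mathcal C_\alpha$ in $C^{r-1}(I)$, uniformly for $w\in B_n$. Let $b$ be $L_\alpha$ applied to the Taylor polynomial of $F(\cdot,w)$ at $0$. Then Lemma~\ref{polylem} gives the inequality with an error $o(A(w)^2)$, and the $c_j$ do not depend on $n$. This is a contradiction.

To prove the claim, note that for bounded $z$ the gradients $\partial_w\partial_s^jF$ at $w_n+Rz$ and at $w_n$ differ by $O(\ell R)$. Also, $A(w_n+Rz)=A+O(DR+\ell R^2)$. We may assume that one of the following two cases occurs.

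First, suppose that $DR/A\to0$. Then $\ell R^2=o(A)$ by \eqref{rest}, so all the limit points agree with the limit $\phi$ of $F(\cdot,w_n)/A$, which satisfies \eqref{sign}. If $\phi=0$, take $\alpha=1$. If $\phi\ne0$ has constant sign, take $\alpha$ proportional to $|\phi|$. Otherwise $(s-s_0)\phi\ge0$ on $I$ for some zero $s_0$ of $\phi$, and we take $\alpha$ proportional to $\phi/(s-s_0)$.

Next, suppose that $A\le CDR$. Then $\ell R=o(D)$ by \eqref{rest}. With $e_n=\partial_wF(\cdot,w_n)/D$ we have, for fixed $z$,
\[
\frac{F(s,w_n+Rz)}{DR}=\frac{F(s,w_n)}{DR}+e_n(s)\cdot z+o(1)\qquad\text{in }C^{r-1}(I).
\]
The left side is bounded in $C^{r-1}(I)$, and its derivative of order $r$ tends to $0$ by \eqref{poly}. So we may assume that it converges to $\phi_0+e\cdot z$, where $\phi_0$ and $e$ are polynomials and $e\ne0$.

The limit satisfies \eqref{sign} for every $z$. Letting $z\to\infty$ in opposite directions, we find that $e(s)\cdot z$ never changes sign as $s$ varies. Hence all the $e(s)$ lie on one ray, that is, $e=\alpha\nu$ with $\alpha$ as above and a constant vector $\nu\ne0$.

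Finally, let $w_n'\in B_n$ and $A'=A(w'_n)$, and suppose that $F(\cdot,w_n')/A'\to\phi$. Since $A'/D\le CR$, we get
\[
F(s,w_n'+zA'/D)/A'\to\phi(s)+\alpha(s)\,\nu\cdot z .
\]
Thus $\phi+x\alpha$ satisfies \eqref{sign} for every real $x$, which means that $\phi\in\mathcal C_\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{multprop}]
We may assume $\ep\le1\le C_\ep$. Let $0\le\zeta(y)\le1$ be smooth, equal to $1$ for $|y|\le c_0$ and to $0$ for $|y|\ge3c_0/2$. We evaluate it at $y=h^{1/2}w$. Take a non-negative partition of unity $\chi_\nu$ for the metric $R^{-2}|dw|^2$, and let $b_\nu$ be given by Lemma~\ref{pointlem} at the centers. Put $b=\zeta^2\sum\chi_\nu b_\nu$ and $\eta=\ep/C_\ep^2$. By Lemma~\ref{pointlem} and \eqref{poly},
\[
\partial_sb+2bF-\eta b^2-1_{|s|\le1/2}(\zeta F)^2+C_1+C_2\ep\Big(1+\sum_iF_i^2\Big)\ge0,
\]
with $C_2$ independent of $\ep$.

When $C_\ep\kappa\le1$, the symbols $b$, $\partial_sb$, $F_i$ and $\zeta F$ are bounded in $S(R^2)$ independently of $\ep$. The left side is then bounded in $S(R^4)$. By the Fefferman--Phong inequality \cite[Theorem~18.6.8]{H}, its Weyl quantization in $w$ is bounded below, independently of $\ep$. For symbols in $S(R^2)$, the symmetrized product of the operators differs from the operator of the product by a bounded operator.

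Now let $u\in\mathcal S$. Integration by parts gives
\[
\int_I\big(((\partial_sb)^wu,u)+2\re(F^wu,b^wu)\big)\,ds=-2\re\int_I((\partial_s-F^w)u,b^wu)\,ds .
\]
Using the Cauchy--Schwarz inequality with weight $\eta$ on the right, we obtain
\begin{multline*}
\int_{|s|\le1/2}\mn{(\zeta F)^wu}^2ds\\
\le\int_I\Big(C\mn u^2+\eta^{-1}\mn{(\partial_s-F^w)u}^2+C_2\ep\sum_i\mn{F_i^wu}^2\Big)ds,
\end{multline*}
with $C$ independent of $\ep$. Return to the original variables and sum over $t_0\in\ell\mathbf Z$, $|t_0|\le2c_0$. Modulo $O(h)$ we have $X_1(e_1)\Theta=\partial_t\Theta$ and $X_1(e_i)\Theta=ih^{-1}\op(f_i)\Theta$ for $i\ge2$, and the cutoffs $\zeta$ and $1_{|t|\le c_0}$ may be removed. This gives \eqref{multest}, after a change of $\ep$.
\end{proof}

\section{The maximal estimate}\label{maxi}

We shall use the following theorem of Nourrigat \cite{N1}; see also Hebisch \cite{He}, where it is generalized. Here $\pi_l$ is the irreducible representation associated with $l\in\fg^*$ by Kirillov's theory.

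\begin{thm}\label{rock}
Let $\Gamma\subset\fg^*$ be closed and invariant under the dilations and the coadjoint action. Let $Q_1,Q_2$ be homogeneous elements of the enveloping algebra of the same positive degree. Suppose that $\pi_l(Q_1)$ is injective on smooth vectors for every $l\in\Gamma\setminus0$. Then there is $C$ such that $\mn{\pi_l(Q_2)y}\le C\mn{\pi_l(Q_1)y}$ for all $l\in\Gamma$ and all smooth vectors $y$.
\end{thm}

With the constants of Proposition~\ref{multprop}, put
\[
Q_\ep=C_0+\ep\sum_ie_i^*e_i+C_\ep Z^*Z-e_2^*e_2 .
\]
Call a unitary representation $\pi$ of $\bg$ \emph{admissible} if $\pi(\phi^**\delta_t(Q_\ep)*\phi)\ge0$ for all $\phi\in C_0^\infty(\bg)$ and all $\ep,t>0$. This means that $\pi$ annihilates the negative parts of these elements of $C^*(\bg)$. So the admissible representations are the representations of a quotient $C^*$-algebra. Since the Kirillov map is continuous, the irreducible ones correspond to a closed invariant set $\Gamma$.

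Let $\pi$ be admissible and let $y$ be a smooth vector with $\pi(Z)y=0$. Letting $\ep\to0$, we get $t^2\mn{\pi(e_2)y}^2\le C_0\mn y^2$ for all $t$. Hence $\pi(e_2)y=\pi(e_1)y=0$, so $y$ is fixed by $\bg$. Theorem~\ref{rock} therefore applies with $Q_1=Z$ and $Q_2=\ol Z$. It gives $\theta<1$ such that
\begin{equation}\label{theta}
\mn{\pi(\ol Z)y}^2\le\theta\,(\pi(\Delta)y,y)
\end{equation}
for all irreducible admissible $\pi$ and all smooth $y$.

Put $\psi=\ol Z*\gamma*\ol Z^*$ and $\Psi_L=\sum_{0\le j<L}\psi_{2^{-j}}=\ol Z*E_L*\ol Z^*$. For a smooth vector $v$, apply \eqref{theta} to $y=\pi(E_L*\ol Z^*)v$. By \eqref{pos} we get $\mn{\pi(\Psi_L)v}^2\le\theta(\pi(\Psi_L)v,v)$. Thus $\mn{\pi(\Psi_L)}\le\theta$ for irreducible admissible $\pi$, and hence for all admissible $\pi$.

\begin{lem}\label{blocklem}
For every $L$ we have $\limsup_{(\ell,h)\to0}\mn{U_\ell(\Psi_L)\Theta}\le\theta$.
\end{lem}

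\begin{proof}
Take $(\ell_n,h_n)\to0$ and unit vectors $v_n$, and put $u_n=\Theta v_n$. Then $\limsup\mn{u_n}\le1$. Along a subsequence, $(U_{\ell_n}(\phi)u_n,u_n)$ converges to a functional on $L^1(\bg)$ of norm $\le1$, which is positive by Lemma~\ref{averlem}. So there is a unitary representation $\pi$ with a cyclic vector $v$, $\mn v\le1$, such that
\[
\mn{\pi(\phi)v}=\lim\mn{U_{\ell_n}(\phi)u_n},\qquad\phi\in C_0^\infty(\bg).
\]
Apply \eqref{multest} with $\ell=t\ell_n$ to $\Theta U_{\ell_n}(\phi)v_n$, and pass to the limit using Lemma~\ref{averlem}. We obtain $(\pi(\phi^**\delta_t(Q_\ep)*\phi)v,v)\ge0$ for all $\phi$. Since $v$ is cyclic, $\pi$ is admissible. Hence $\mn{\pi(\Psi_L)v}\le\theta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{maxprop}]
Let $T_j=U_{2^{-j}}(\psi)$, and define $T_j'$ in the same way from $\ol Z*\gamma*Z^*$. For large $i,j$ we have
\begin{equation}\label{orth}
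\mn{T_i^*T_j}+\mn{T_iT_j^*}\le C2^{-|i-j|}.
\end{equation}
In fact, by Lemma~\ref{averlem} we can split off a first order factor $X_\ell(W)$, $W=Z$ or $\ol Z$, from the operator with the smaller scale $\ell$. If $\ell'$ is the larger scale, then $X_\ell(W)=(\ell/\ell')X_{\ell'}(W)$, and $X_{\ell'}(W)$ is absorbed by the other operator. The estimate \eqref{orth} also holds for $T'_j$, and for $T_j\Theta$ since $[T_j,\Theta]=O(2^{-j})$. By the Cotlar--Stein lemma, the sums of the $T_j$ and of the $T_j'$ are uniformly bounded.

We claim that there are $j_0$, $h_0$ and $\theta'<1$ such that
\begin{equation}\label{contr}
\Big\|\sum_{j_0\le j\le j_1}T_j\Theta\Big\|\le\theta'\qquad\text{for all $j_1$ and all $h\le h_0$.}
\end{equation}
Fix a large $L$. By Lemma~\ref{blocklem} we can choose $j_0$ and $h_0$ so that every sum of at most $L^2$ consecutive terms has norm $\le\theta+1/L$. Delete the terms whose index lies in $L$ given consecutive residue classes modulo $L^2$. The remaining terms form blocks separated by gaps of length $L$. By \eqref{orth} and the Cotlar--Stein lemma, their sum has norm at most $\theta+1/L+C2^{-L/2}$. Averaging over the $L^2$ positions of the gaps gives $1-1/L$ times the full sum. This proves \eqref{contr} when $L$ is large.

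Put $\mathbf Z=X_1(Z)=ih^{-1}\op(\chi q)$ and $\ol{\mathbf Z}=X_1(\ol Z)=ih^{-1}\op(\chi\ol q)$. By Lemma~\ref{averlem},
\[
\ol{\mathbf Z}\,U_{2^{-j}}(\gamma*\Delta)=T_j\ol{\mathbf Z}+T'_j\mathbf Z+O(2^{-j}),\qquad \ol{\mathbf Z}\,U_{2^{-j_0}}(\sigma)=O(2^{j_0}).
\]
Let $u=\op(\vartheta_1)v$, where $\vartheta=1$ near $\supp\vartheta_1$. Then $\mn{(I-\Theta)\ol{\mathbf Z}u}\le C\mn v$. From \eqref{repro} and \eqref{contr} we obtain
\[
\mn{\ol{\mathbf Z}u}\le\theta'\mn{\ol{\mathbf Z}u}+C\mn{\mathbf Zu}+C\mn v .
\]
This gives \eqref{maxest} for $\vartheta_1$ when $h\le h_0$. For $h\ge h_0$ the estimate is trivial.
\end{proof}

\section{The propagation of defects}\label{propag}

We now prove Theorem~\ref{defect}. The defect set $S$ is closed and conic, and it is not empty since $\mn{u_n}_{(s)}=1$. Let $\varphi$ be real and smooth, with $\varphi\le\varphi(\rho_0)=0$ on $S$ near $\rho_0$. Assume that $H_{\lambda_j}\varphi(\rho_0)\ne0$ for every eigenvalue vanishing at $\rho_0$. We have to show that $\rho_0\notin S$.

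Use analytic local coordinates and \eqref{diag}. Let $A$ and $B$ be operators whose symbols are equal to $|\xi|^{s+1-m}b^*$ and $|\xi|^s(a^*)^{-1}$ near $\rho_0$. Microlocally, $AP^*B^{-1}$ has the Weyl symbol $\diag(q_j)+c$ modulo $S^{-1}$. Here $q_j=|\xi|^{1-m}\ol\lambda_j$ is analytic and satisfies $(\ol\Psi)$. The matrix $c$ is homogeneous of degree $0$, and it is analytic if $N>1$.

The sequence $w_n=Bu_n$ is bounded in $L^2$, tends weakly to $0$, and has the defect set $S$ near $\rho_0$. Its components satisfy
\begin{equation}\label{sys}
q_j^ww_{j,n}+\sum_lc_{jl}^ww_{l,n}\to0\qquad\text{in $L^2$, microlocally near $\rho_0$.}
\end{equation}
If $q_j(\rho_0)\ne0$, then $w_{j,n}\to0$ near $\rho_0$ by ellipticity. We discard these components, so that all the $q_j$ vanish at $\rho_0$.

Let $\chi$ be a real cutoff, equal to $1$ near $\rho_0$ and supported so close to $\rho_0$ that Lemma~\ref{noether} and Proposition~\ref{maxprop} apply. Let $\vartheta_0\in C_0^\infty$ be equal to $1$ near $\rho_0$ and be supported where $\chi=1$. To treat all frequencies at once, we work in the Hilbert space
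\[
\mathcal H=L^2\big((0,1),dh/h;L^2(\br^d)\big),\qquad v_{j,n}(h)=\op(\vartheta_0)w_{j,n},
\]
on which semiclassical operators act for each $h$ separately.

For $\vartheta\in C_0^\infty(\{\xi\ne0\})$, the operator $\int_0^1\op(\vartheta)^*\op(\vartheta)\,dh/h$ has order $0$ and the principal symbol $\int_0^\infty|\vartheta(x,t\xi)|^2dt/t$. Hence $v_{j,n}$ is bounded in $\mathcal H$. We have $\op(\vartheta)v_{j,n}\to0$ if $\supp\vartheta$ is disjoint from $S$. Conversely, $\rho_0\notin S$ if this convergence holds for all $j$ with some $\vartheta$ such that $\vartheta(\rho_0)\ne0$. Since $\op(\vartheta_0)$ is compact for fixed $h$, dominated convergence gives $h^{1/2}v_{j,n}\to0$. So errors $O(h^{1/2})$ are negligible.

By \eqref{sys}, the sequence $h^{-1}\op(\chi q_j)v_{j,n}$ is bounded in $\mathcal H$, and
\begin{equation}\label{hsys}
\op(\vartheta)\Big(h^{-1}\op(\chi q_j)v_{j,n}+\sum_l\op(\chi c_{jl})v_{l,n}\Big)\to0
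\end{equation}
when $\vartheta$ is supported near $\rho_0$.

For a non-empty set $J$ of indices, let $g_i$ run through a basis of the formal brackets of length $\le r$, evaluated on the functions $\chi\re q_j$ and $\chi\im q_j$, $j\in J$. Here $r=k+1$, and $k$ is so large that Lemma~\ref{noether} holds for every $J$. Put
\[
U^J(a)=\exp\Big(ih^{-1}\sum_ia_i\op(g_i)\Big),\qquad T^J(\phi)=\int\op(\phi(a,\cdot))\,U^J(a)\,da,
\]
for $\phi(a,\rho)\in C_0^\infty$. We write $U^J(\psi)=\int\psi(a)U^J(a)\,da$ and $U^l=U^{\{l\}}$.

Proposition~\ref{maxprop} shows that $h^{-1}\op(\chi\ol q_l)v_{l,n}$ is also bounded in $\mathcal H$. Therefore \eqref{approx} gives, for small dyadic $\ell$,
\begin{equation}\label{equi}
\mn{v_{l,n}-U^l(\sigma_\ell)v_{l,n}}_{\mathcal H}\le C\ell\qquad\text{for all }n .
\end{equation}

We say that $v_l$ is \emph{$J$-null} if $T^J(\phi)v_{l,n}\to0$ for all $\phi$ supported in some fixed neighborhood of $(0,\rho_0)$.

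\begin{lem}\label{holm}
If $v_l$ is $J$-null for every $l\notin J$, then $v_j$ is $J$-null for every $j\in J$.
\end{lem}

\begin{lem}\label{decouple}
If $l\notin J$ and $v_l$ is $(J\cup\{l\})$-null, then $v_l$ is $J$-null.
\end{lem}

These lemmas prove Theorem~\ref{defect}. In fact, by downward induction on the size of $J$, every $v_l$ is $J$-null for every $J$. Taking $J=\{l\}$ and using \eqref{equi}, we get $\limsup\mn{\op(\vartheta)v_{l,n}}\le C\ell$ for a fixed $\vartheta$ with $\vartheta(\rho_0)\ne0$ and arbitrarily small $\ell$. Thus $\rho_0\notin S$.

\begin{proof}[Proof of Lemma~\ref{holm}]
We omit the superscript $J$, and let $\Phi_a$ be the time one Hamilton flow of $\sum a_ig_i$. By Duhamel's formula and \eqref{egorov},
\begin{equation}\label{duh}
\partial_{a_i}U=ih^{-1}\op(G_i)U+O(h),\qquad G_i(a,\cdot)=\int_0^1g_i\circ\Phi_{ta}\,dt .
\end{equation}
Near $(0,\rho_0)$, Lemma~\ref{noether} gives $(g_i\circ\Phi_a)=\mathsf M(a,\cdot)(g_i)$, where $\mathsf M$ is an analytic matrix with $\mathsf M(0,\cdot)=I$. So the $G_i$ and the $g_i$ are related by an invertible analytic matrix. In particular,
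\[
q_j\circ\Phi_a=\sum_i\beta_{ji}G_i,\qquad j\in J,
\]
with analytic $\beta_{ji}(a,\rho)$. Put $L_j=\sum_i\beta_{ji}\partial_{a_i}$.

For smooth $w$ we have $\partial_{a_i}(w\circ\Phi_a)=\{G_i,w\circ\Phi_a\}$, which is the classical form of \eqref{duh}. Let $\Sigma$ be the set where all the $g_i$ vanish. For $\rho\in\Sigma$ we have $G_i(a,\rho)=0$, and hence
\begin{equation}\label{proj}
L_j\big(w(\Phi_a\rho)\big)=(H_{q_j}w)(\Phi_a\rho),\qquad\rho\in\Sigma .
\end{equation}

Fix $\phi_0$ and $j_0\in J$, and put $y_n=T(\phi_0)v_{j_0,n}$. Any subsequence has a further subsequence along which the limits
\[
\int\vartheta\,d\mu=\lim(\op(\vartheta)y_n,y_n)_{\mathcal H},\qquad\Lambda_l(\phi)=\lim(T(\phi)v_{l,n},y_n)_{\mathcal H}
\]
exist for all test functions. Here $\mu$ is a positive measure, by the sharp G\aa rding inequality. We have $|\Lambda_l(\phi)|\le C\int\mn{\phi(a,\cdot)}_{L^2(\mu)}da$. So $\Lambda_l=W_l\,da\,d\mu$, where $W_l$ is locally square integrable.

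We shall show that the $W_j$ vanish in a neighborhood of $(0,\rho_0)$ which does not depend on $\phi_0$ or on the subsequence. If $\phi_0$ is supported there, then $\lim\mn{y_n}^2=\Lambda_{j_0}(\phi_0)=0$, which proves the lemma.

By \eqref{duh} and integration by parts, $T(G_i\phi)=O(h)$. Hence $W_l=0$ almost everywhere outside $\Sigma$. By \eqref{egorov}, we also have $W_l=0$ where $\Phi_a\rho\notin S$, and in particular where $\varphi(\Phi_a\rho)>0$. Next, \eqref{calc}, \eqref{egorov} and \eqref{duh} give
\[
\op(\phi)\,U\,ih^{-1}\op(\chi q_j)=\sum_i\op(\phi\beta_{ji})\partial_{a_i}U+\op\Big(c_j^0\phi+\tfrac12\sum_iG_i\{\phi,\beta_{ji}\}\Big)U+O(h),
\]
where $c_j^0=\frac12\sum_i\{G_i,\beta_{ji}\}$ is analytic. Integrate this in $a$, apply it to $v_{j,n}$, and use \eqref{hsys}. The terms containing a factor $G_i$ do not contribute to the limit. The terms with $l\notin J$ do not contribute either, by the hypothesis.

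Take $\phi=\phi_1(a)\phi_2(\rho)$, with $\phi_1$ in a countable dense set. We find that for $\mu$-almost every $\rho\in\Sigma$ near $\rho_0$, the functions $W_j(\cdot,\rho)$ satisfy
\begin{equation}\label{lift}
(L_j+c_j^0)W_j+i\sum_{l\in J}c_{jl}(\Phi_a\rho)W_l=0,\qquad j\in J,
\end{equation}
in the sense of distributions in a fixed ball $|a|<2\delta$.

Put $\varphi_\rho(a)=\varphi(\Phi_a\rho)-|a|^2$. If $\delta$ is small and $\rho\in\Sigma$ is close to $\rho_0$, then \eqref{proj} shows that $L_j\varphi_\rho\ne0$ for $|a|\le\delta$ and all $j\in J$. So the level surfaces of $\varphi_\rho$ are non-characteristic for \eqref{lift}.

Suppose first that $c$ is analytic. By Holmgren's theorem (see \cite[Theorem~8.6.5]{H}; it holds equally for square systems), $\varphi_\rho$ has no local maximum on the support of $(W_j(\cdot,\rho))_{j\in J}$ in $|a|<\delta$. On the part of this support where $|a|=\delta$, we have $\varphi_\rho\le-\delta^2$. Hence the $W_j$ vanish where $|a|<\delta$ and $\varphi_\rho(a)>-\delta^2$. This is a fixed neighborhood of $(0,\rho_0)$, as required.

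It remains to justify the use of Holmgren's theorem when $N=1$ and $c$ is only smooth. As in \cite{DH}, we remove $c$ by solving an equation along the bicharacteristic leaf. Write $q=q_1$, and let $\mathcal L$ be the local orbit of $H_{\re q}$ and $H_{\im q}$ through $\rho\in\Sigma$. By Nagano's theorem \cite{Na}, it is an analytic manifold to which all the $H_{g_i}$ are tangent. It is contained in $\Sigma$, and $a\mapsto\Phi_a\rho$ maps smoothly into it.

In the coordinates of \eqref{normal}, the vector field $H_q$ on $\mathcal L$ is a non-vanishing multiple of $\partial_t+iH_f$, and both $\partial_t$ and $H_f$ are tangent to $\mathcal L$. So $\mathcal L$ is locally the product of a $t$ interval and a manifold in the $y$ variables, and $f=0$ on $\mathcal L$. For $y$ in this manifold and any $z$, the function
\[
t\mapsto\partial_yf(t,y)\cdot z=\lim_{\ep\to0+}f(t,y+\ep z)/\ep
\]
satisfies \eqref{sign}, and so does its negative. Thus it never changes sign. This means that the vector field $\partial_t+iH_f$ on $\mathcal L$ satisfies condition $(P)$. It is therefore locally solvable in $C^\infty$, by \cite[Section~26.11]{H}.

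Near any given point of $\mathcal L$ we can thus solve $H_qw=c$ with $w\in C^\infty(\mathcal L)$. By \eqref{proj} and \eqref{lift}, the function $e^{iw(\Phi_a\rho)}W_1(a,\rho)$ is annihilated by the analytic operator $L_1+c_1^0$. It has the same support as $W_1(\cdot,\rho)$, so the argument above applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{decouple}]
Write $v_n=v_{l,n}$ and $J'=J\cup\{l\}$, and let $g_1',\dots,g'_{n'}$ be the brackets belonging to $J'$. Put $T=T^J(\phi)U^l(\sigma_\ell)$. By \eqref{equi}, it suffices to prove that $Tv_n\to0$ when $\ell$ is small and $\phi$ is supported in a fixed small neighborhood of $(0,\rho_0)$.

Let $\varkappa=rn'$. By the spectral theorem and H\"older's inequality, it is enough to show that
\begin{equation}\label{power}
\big((T^*T)^\varkappa v_n,v_n\big)\to0 .
\end{equation}
By \eqref{egorov},
\[
(T^*T)^\varkappa=\int\op(\Psi(b,\cdot))\,\Omega(b)\,db+O(h).
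\]
Here $\Omega(b)$ is a product of $\varkappa$ blocks $U^lU^JU^JU^l$ with independent parameters $b$, and $\Psi\in C_0^\infty$ is supported close to $(0,\rho_0)$. As in \eqref{duh},
\begin{equation}\label{duh2}
\partial_{b_\nu}\Omega=ih^{-1}\op(G_\nu)\Omega+O(h),\qquad G_\nu=\sum_i\mathsf M_{\nu i}(b,\cdot)g'_i,
\end{equation}
where $\mathsf M$ is analytic for $b$ in a product of small balls and $\rho$ near $\rho_0$.

Fix such a $\rho$. Let $\mathcal I$ be the ideal generated by the $g_i'$ in the ring of real analytic germs at $\rho$, and let $\mathfrak m$ be the maximal ideal. The space $V=\mathcal I/\mathfrak m\mathcal I$ has dimension $\le n'$. We claim that the classes of the $G_\nu(b,\cdot)$ span $V$ for almost every $b$.

Let $V_j(b)$ be the span of the classes coming from the first $j$ blocks, and let $d_j$ be its maximal dimension. By analyticity, $d_j$ is attained for almost every $b$. It suffices to show that $d_{j+r}=d_j$ implies $d_j=\dim V$.

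Choose the parameters $b$ of the first $j$ blocks so that $\dim V_j(b)=d_j$, and let $\Phi_b$ be the canonical transformation of these blocks. If $d_{j+r}=d_j$, then $V_j(b)$ contains the class of $G_\nu(b',\cdot)\circ\Phi_b$ for all parameters $b'$ of the next $r$ blocks. Let each of these blocks depend on a single coordinate. In this way we obtain all the functions
\[
\big(e^{t_1H_{f_1}}\cdots e^{t_{i-1}H_{f_{i-1}}}f_i\big)\circ\Phi_b,\qquad i\le r,
\]
where $f_1,\dots,f_i$ are any of the real and imaginary parts of the eigenvalues $q_{j'}$, $j'\in J'$. Differentiating once in each $t$ variable at $0$, we find that $V_j(b)$ contains the classes of all the $g_i'\circ\Phi_b$. These functions are related to the $g_i'$ by an invertible matrix, so $V_j(b)=V$. This proves the claim.

Suppose that the classes span $V$ at $(b_0,\rho)$. By \eqref{duh2}, there is then a constant matrix $\beta^0$ such that
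\[
(I-\mathsf E(b,\cdot))(g_i')=\beta^0(G_\nu(b,\cdot)),
\]
where $\mathsf E$ is analytic and vanishes at $(b_0,\rho)$. Inverting $I-\mathsf E$, we get $g_i'=\sum_\nu\beta_{i\nu}G_\nu$ with smooth $\beta_{i\nu}$ near $(b_0,\rho)$. Let $\mathcal G$ be the open set of points $(b,\rho)$ near which such a representation exists. For each $\rho$ it contains almost every $b$.

Given $\ep>0$, apply Dini's theorem to cutoff functions increasing to $1_{\mathcal G}$. This gives $\Psi'\in C_0^\infty(\mathcal G)$ with $\supp\Psi'\subset\supp\Psi$ and $\sup_\rho\int|\Psi-\Psi'|^2db\le\ep^2$. Put
\[
y_n=\int\op(\Psi'(b,\cdot))\,\Omega(b)v_n\,db .
\]
Since $\Omega(b)$ is unitary, the Cauchy--Schwarz inequality in $b$ and the sharp G\aa rding inequality give
\begin{equation}\label{close}
\limsup\mn{(T^*T)^\varkappa v_n-y_n}\le C\ep .
\end{equation}
By a partition of unity, the $\beta_{i\nu}$ can be defined near all of $\supp\Psi'$. Then \eqref{duh2} gives
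\[
ih^{-1}\op(g_i')\op(\Psi')\Omega=\sum_\nu\op(\Psi'\beta_{i\nu})\partial_{b_\nu}\Omega+O(1).
\]
Integrating by parts, we see that $h^{-1}\op(g_i')y_n$ is bounded in $\mathcal H$ for every $i$. Hence $\mn{U^{J'}(a)y_n-y_n}\le C_\ep|a|$.

Let $\psi\ge0$ be smooth, with integral $1$ and support in $|a|\le\delta$. Let $\vartheta$ be a real cutoff near $\rho_0$ which equals $1$ on the projection of $\supp\Psi$. Then
\[
\limsup|(v_n,y_n)|\le\limsup\big|(\op(\vartheta)U^{J'}(\psi)v_n,y_n)\big|+C_\ep\delta .
\]
The first term on the right is $0$, since $v_l$ is $J'$-null. Letting $\delta\to0$ and then $\ep\to0$ in \eqref{close}, we obtain \eqref{power}. This completes the proof of Lemma~\ref{decouple}, and thus of Theorems~\ref{defect} and~\ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMY} I. Androulidakis, O. Mohsen and R. Yuncken, \emph{A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer--Nourrigat conjecture}, arXiv:2201.12060.

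\bibitem{BF} R. Beals and C. Fefferman, \emph{On local solvability of linear partial differential equations}, Ann. of Math. \textbf{97} (1973), 482--498.

\bibitem{B} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969), 277--304.

\bibitem{CNSW} M. Christ, A. Nagel, E. M. Stein and S. Wainger, \emph{Singular and maximal Radon transforms: analysis and geometry}, Ann. of Math. \textbf{150} (1999), 489--577.

\bibitem{D1} N. Dencker, \emph{The resolution of the Nirenberg--Treves conjecture}, Ann. of Math. \textbf{163} (2006), 405--444.

\bibitem{D2} N. Dencker, \emph{On the solvability of systems of pseudodifferential operators}, arXiv:0801.4043.

\bibitem{DH} J. J. Duistermaat and L. H\"ormander, \emph{Fourier integral operators II}, Acta Math. \textbf{128} (1972), 183--269.

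\bibitem{G} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations \textbf{16} (1991), 1761--1794.

\bibitem{HS} N. Hanges and J. Sj\"ostrand, \emph{Propagation of analyticity for a class of non-micro-characteristic operators}, Ann. of Math. \textbf{116} (1982), 559--577.

\bibitem{He} W. Hebisch, \emph{On operators satisfying the Rockland condition}, Studia Math. \textbf{131} (1998), 63--71.

\bibitem{HN} B. Helffer and J. Nourrigat, \emph{Hypoellipticit\'e maximale pour des op\'erateurs polyn\^omes de champs de vecteurs}, Birkh\"auser, Boston, 1985.

\bibitem{H78} L. H\"ormander, \emph{Propagation of singularities and semiglobal existence theorems for (pseudo-)differential operators of principal type}, Ann. of Math. \textbf{108} (1978), 569--609.

\bibitem{H} L. H\"ormander, \emph{The analysis of linear partial differential operators I--IV}, Springer, Berlin, 1983--1985.

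\bibitem{Hu} A. Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. \textbf{78} (1984), 253--266.

\bibitem{L1} N. Lerner, \emph{Nonsolvability in $L^2$ for a first order operator satisfying condition $(\psi)$}, Ann. of Math. \textbf{139} (1994), 363--393.

\bibitem{L2} N. Lerner, \emph{Solving pseudo-differential equations}, Proceedings of the ICM (Beijing, 2002), arXiv:math/0304335.

\bibitem{L3} N. Lerner, \emph{Cutting the loss of derivatives for solvability under condition $(\Psi)$}, Bull. Soc. Math. France \textbf{134} (2006), 559--631.

\bibitem{Me} R. Melrose, \emph{Propagation for the wave group of a positive subelliptic second-order differential operator}, Hyperbolic equations and related topics, Academic Press, Boston, 1986, 181--192.

\bibitem{Mo} O. Mohsen, \emph{Microlocal maximal hypoellipticity from the geometric viewpoint: I}, arXiv:2601.22122.

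\bibitem{Na} T. Nagano, \emph{Linear differential systems with singularities and an application to transitive Lie algebras}, J. Math. Soc. Japan \textbf{18} (1966), 398--404.

\bibitem{NT} L. Nirenberg and F. Treves, \emph{On local solvability of linear partial differential equations I, II}, Comm. Pure Appl. Math. \textbf{23} (1970), 1--38, 459--509; correction, \textbf{24} (1971), 279--288.

\bibitem{N1} J. Nourrigat, \emph{In\'egalit\'es $L^2$ et repr\'esentations de groupes nilpotents}, J. Funct. Anal. \textbf{74} (1987), 300--327.

\bibitem{N2} J. Nourrigat, \emph{Syst\`emes sous-elliptiques}, S\'eminaire Goulaouic--Schwartz 1986--1987, expos\'e 5.

\bibitem{Tr} J.-M. Tr\'epreau, \emph{Sur la r\'esolubilit\'e analytique microlocale des op\'erateurs pseudodiff\'erentiels de type principal}, thesis, Universit\'e de Reims, 1984.

\bibitem{Z} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., Providence, 2012.

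\end{thebibliography}

\end{document}
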